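\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Qbb}{\mathbb Q}
\newcommand{\Ebb}{\mathbb E}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\one}{\mathbf 1}
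\newcommand{\dd}{\,{\rm d}}
\newcommand{\bM}{\overline M}
\newcommand{\bT}{\overline T}
\newcommand{\bmu}{\overline\mu}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{The random Lorentz gas is Kolmogorov but not Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a particle moving among frozen random scatterers in the plane, the
configuration being observed from the particle. For every stationary ergodic law on
dispersing configurations with uniformly bounded geometry and finite horizon, we show
that the collision map and the flow have the Kolmogorov property. When the law has
positive entropy, as it does for independent random cells, neither of them is
Bernoulli, and the collision map is not loosely Bernoulli.
\end{abstract}

\maketitle

\section{Introduction}

The randomness of a probability preserving dynamical system is measured by a
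hierarchy of properties, at the top of which stand the following two. A system has the
\emph{Kolmogorov property}, or is $K$, if each of its non-trivial factors has positive
entropy. It is \emph{Bernoulli} if it is isomorphic to the shift on a sequence of
independent and identically distributed random variables. Bernoulli systems are $K$.
Ornstein~\cite{Ornstein} disproved the converse, and Feldman~\cite{Feldman} found
$K$-systems which are not even \emph{loosely Bernoulli}, that is, which have no induced
map in common with a Bernoulli shift.

\smallskip

One may then ask where such systems occur. Kalikow~\cite{Kalikow} proved that the
simple random walk in random scenery is one of them, and den Hollander and
Steif~\cite{dHS} treated more general recurrent walks, including planar ones. Smooth
examples are given in~\cite{Katok,Rudolph,KRV,DDKN}. These are skew products: an
autonomous system drives a second one, which does not act back on it. The standard
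models of classical mechanics have behaved differently (see the survey~\cite{OW91}).
The periodic Lorentz gas, taken modulo its lattice, is $K$ by Sinai~\cite{Sinai} and
Bernoulli by Gallavotti and Ornstein~\cite{GO}. Chernov and Haskell~\cite{CH} showed
that $K$ implies Bernoulli for non-uniformly hyperbolic systems with singularities,
which covers stadia and finite systems of hard balls. To our knowledge, no standard
mechanical model has been shown to separate the two properties, unless it is decorated
with labels which have no effect on the motion.

\smallskip

We show that the planar \emph{random} Lorentz gas separates them. In this model the
scatterers are drawn once and for all from a stationary law. Recentring the plane on
the particle gives a probability preserving system, which for a periodic configuration
is the Sinai billiard. Up to the choice of a cross-section, it was introduced by
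Lenci~\cite{Lenci06}, and three earlier results bear on it. The first one is the
ergodicity of aperiodic Lorentz gases which are recurrent~\cite{Lenci03}. The second
one concerns independent cells: the recentred system is topologically transitive, and
is ergodic if almost every configuration is recurrent~\cite{Lenci06}. The third one is
a $K$-property in infinite measure for a fixed configuration, due to Canestrari and
Lenci~\cite{CL}, again under the assumption of recurrence. This assumption was verified
for random tubes in~\cite{CLS}. None of these works addresses the Bernoulli property
of the recentred system.

\smallskip

Our main result states, for dispersing configurations with uniformly bounded geometry
and finite horizon, in discrete and in continuous time, that
\begin{align*}
 \text{ergodic law}\quad&\Longrightarrow\quad K,\\
 \text{ergodic law with positive entropy}\quad&\Longrightarrow\quad K\text{ and not Bernoulli}.
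\end{align*}
We make no assumption of recurrence, of low density or of weak disorder. In
particular, moving the scatterers of a periodic gas by arbitrarily small independent
amounts preserves the $K$-property and destroys the Bernoulli property.

\smallskip

The difference with a random walk in random scenery is that the scenery now determines
the walk. We deal with this in two stages.

First, we prove a version of Kalikow's theorem in which the walk may depend on the
scenery in an arbitrary way. It only requires a sublinear range and a polynomial
estimate on the spreading of the walk. The multiscale scheme comes
from~\cite{Kalikow,Rudolph,dHS}. We combine it with the extremality of Bernoulli
systems~\cite{Thouvenot,MS}, in a form which follows from Marton's
inequality~\cite{Marton}.

Second, we check these two requirements in each fixed configuration. They follow from
a Poincar\'e inequality for functions which are constant on stable manifolds. This
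inequality compares the billiard with a reversible walk on the scatterers, as the
sector condition does for centred Markov chains~\cite{Mathieu}. The range condition
amounts to recurrence, conjectured in~\cite{Lenci06}, so we include a proof of
recurrence as an intermediate step.

\smallskip

Section~\ref{sec:main} contains the definitions, the statements and the facts on
dispersing billiards which we take from the literature. The abstract criterion is
established in Section~\ref{sec:gene}. Section~\ref{sec:fixed} deals with a fixed
configuration. In Section~\ref{sec:random} we return to the random gas, and treat the
collision map and then the flow.

\section{Context and main results}\label{sec:main}

\subsection{General context}

Let $(X,\nu,S)$ be an invertible probability preserving system on a standard
probability space. A \emph{walk in a scenery} over this system consists of an
integrable step function $G:X\to\Z^2$ and of a measurable map
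$\zeta:X\to\{0,1\}^{\Z^2}$ such that
\begin{equation*}
 \zeta(Sz)(a)=\zeta(z)(a+G(z))\qquad\text{for all }a\in\Z^2 .
\end{equation*}
We write $G_n:=\sum_{k=0}^{n-1}G\circ S^k$, and use the same notation for other
Birkhoff sums. Lattices are endowed with the supremum norm. Nothing is assumed about
the joint law of the walk and the scenery.

\begin{hypothesis}\label{hyp}\
\begin{enumerate}[(H1)]
\item The law of $\zeta$ is absolutely continuous with respect to the product measure
$\Qbb:=(q,1-q)^{\otimes\Z^2}$, for some $q\in[1/2,1)$.
\item Almost surely, $\#\{G_0,\ldots,G_{n-1}\}=o(n)$.
\item There exist a set $B$ with $\nu(B)>0$ and $\beta\in(0,1)$ such that
\begin{equation*}
 \sum_{k=0}^{n-1}\nu\big(B\cap S^{-k}B\cap\{|G_k|\le n^\beta\}\big)=O(n^{1-\beta}).
\end{equation*}
\end{enumerate}
\end{hypothesis}

Bernoulli shifts may have finite or infinite entropy. Two ergodic systems are
\emph{Kakutani equivalent} if they have isomorphic induced maps. A system with positive
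entropy is loosely Bernoulli exactly when it is Kakutani equivalent to a Bernoulli
shift~\cite{Feldman,ORW}.

\subsection{Random Lorentz gas}

Fix $0<\kappa_-<\kappa_+$ and $0<\tau_-<\tau_+$. A \textbf{table} $\omega$ is a family
of compact convex subsets of $\R^2$ with $C^3$ boundaries, called scatterers, such that:
\begin{itemize}
\item the curvature of the boundaries lies in $[\kappa_-,\kappa_+]$, and its derivative
with respect to arc length is bounded by $\kappa_+$ and $\kappa_+$-Lipschitz;
\item distinct scatterers are at distance at least $\tau_-$;
\item every closed segment of length $\tau_+$ meets a scatterer (finite horizon).
\end{itemize}
The set $\Omega$ of tables is compact for the local $C^2$ convergence of boundaries.

\smallskip

In a table $\omega$, a point particle travels at unit speed and is reflected
elastically by the scatterers. The outgoing vectors based on a scatterer $O$ form a
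cylinder $M_O$ with coordinates $(r,\varphi)$, where $r$ is the arc length and
$\varphi\in[-\pi/2,\pi/2]$ is such that $\sin\varphi$ is the tangential velocity. The
collision map $T$ acts on $M:=\bigsqcup_{O\in\omega}M_O$ and preserves the infinite
measure ${\rm d}\mu=\cos\varphi\dd r\dd\varphi$. The free flight is denoted by
$\tau:M\to[\tau_-,\tau_+]$. All these objects depend on $\omega$.

\smallskip

The \emph{cell} of $O$, and of the points of $M_O$, is the element $a\in\Z^2$ such
that the barycentre of $O$ lies in $a+[0,1)^2$. Let $\Pbb$ be a probability measure on
$\Omega$, invariant under the translations $\omega\mapsto\omega-a$, $a\in\Z^2$. The
\textbf{random Lorentz gas seen from the particle} is the system $(\bM,\bmu,\bT)$ given by
\begin{equation*}
 \bM:=\{(\omega,x):\ x\in M\text{ has cell }0\},\qquad
 \bT(\omega,x):=\big(\omega-F(\omega,x),\,Tx-F(\omega,x)\big),
\end{equation*}
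where $F(\omega,x)$ is the cell of $Tx$, and $\bmu$ is the probability measure
proportional to ${\rm d}\mu(x)\dd\Pbb(\omega)$. The function $F$ is bounded. The
invariance of $\bmu$ follows from those of $\mu$ and $\Pbb$. The \textbf{random Lorentz
flow} $(\Phi_t)_{t\in\R}$ is the suspension flow over $\bT$ with roof function $\tau$,
endowed with its natural probability measure.

\subsection{Results for transformations}

We begin with the abstract criterion.

\begin{theorem}\label{thm:gene}
If $(X,\nu,S)$ carries a walk in a scenery which satisfies Hypothesis~\ref{hyp}, then
it is not Bernoulli.
\end{theorem}

Our main theorem is the following. The ergodicity and the entropy of $\Pbb$ refer to
the action of $\Z^2$ by translations.

\begin{theorem}\label{thm:map}
Assume that $\Pbb$ is ergodic.
\begin{enumerate}[(i)]
\item The system $(\bM,\bmu,\bT)$ has the Kolmogorov property.
\item If $\Pbb$ has positive (possibly infinite) entropy, then $(\bM,\bmu,\bT)$ is not
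Kakutani equivalent to any Bernoulli shift. In particular, it is neither Bernoulli nor
loosely Bernoulli.
\end{enumerate}
\end{theorem}

The entropy assumption cannot simply be removed: when $\Pbb$ is the Dirac mass at a
$\Z^2$-periodic table, the system is Bernoulli~\cite{GO}.

\subsection{Results for flows}

The same dichotomy holds in continuous time.

\begin{theorem}\label{thm:flow}
Assume that $\Pbb$ is ergodic, and let $s>0$. Then $\Phi_s$ has the Kolmogorov property.
If $\Pbb$ has positive entropy, then $\Phi_s$ is not Bernoulli.
\end{theorem}

\begin{corollary}\label{cor:iid}
Consider a $\Z^2$-periodic table in which every line meets the interior of a scatterer.
There exists $\varepsilon>0$ with the following property. If the scatterers are
translated by independent, identically distributed, non-constant random vectors of norm
at most $\varepsilon$, then the resulting collision map and flow are $K$ and not
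Bernoulli.
\end{corollary}

\begin{proof}
For small $\varepsilon$, compactness shows that all the perturbed configurations are
tables, after a change of $\tau_\pm$. The translation vectors can be read from the
table. Hence $\Pbb$ is isomorphic to a non-trivial Bernoulli action of $\Z^2$, which is
ergodic and has positive entropy.
\end{proof}

\subsection{Hyperbolic estimates}\label{subsec:hyp}

From now on, except in Section~\ref{sec:gene}, the letters $C$ and $c$ denote positive
constants which depend only on $\kappa_\pm$ and $\tau_\pm$. Further dependence is shown
by a subscript.

We cut each $M_O$ into the usual homogeneity strips, along the lines
$|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$. An \emph{unstable curve} is a curve contained in
one strip, with slope ${\rm d}\varphi/{\rm d}r$ in $[\kappa_-,\kappa_++1/\tau_-]$ and
with curvature bounded by a suitable constant. Its length is $|W|$ and its length
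measure is $m_W$. The \emph{components} of $T^nW$ are the curves obtained by cutting,
at each step, along the singularities and the boundaries of the strips. For $x\in W$,
let $r_n(x)$ be the distance from $T^nx$ to the nearest endpoint of its component.

Stable and unstable \emph{manifolds} always mean maximal homogeneous local manifolds.
The unstable manifold of $x$ is $W(x)$. The distances from $x$ to the nearest endpoints
of its unstable and stable manifolds are $r^u(x)$ and $r^s(x)$. Finally, for a tangent
vector $\xi=(\xi_r,\xi_\varphi)$, we set $|\xi|_p:=\cos\varphi\,|\xi_r|$.

\begin{properties}\label{prop:std}
There exist $\Lambda>1$, $\vartheta\in(0,1)$ and $\delta_0>0$ such that the following
statements, and their time reversals, hold in every table.
\begin{enumerate}[(I)]
\item The set $\Scal^+$ of interior points of $M$ at which some positive iterate of $T$
is singular is a countable union of $C^1$ curves with negative slope. At any other
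interior point, if $\xi\ne0$ and $\xi_r\xi_\varphi\ge0$, then
$|DT^n\xi|_p\ge\Lambda^{n-1}|DT\xi|_p>0$ for all $n\ge1$.

\item The unstable manifolds are unstable curves and form a measurable partition of $M$
modulo $\mu$. If $W$ is one of them, so is each component $V$ of $T^nW$, and
$|T^{-n}V|\le C\Lambda^{-n}$. The conditional probability $\mu_W$ on $W$ has a density
$\rho_W$ with respect to $m_W$, and $|\ln\rho_W(x)-\ln\rho_W(y)|\le Cd(x,y)^{1/3}$.

\item For every unstable manifold $W$, $n\ge0$ and $\varepsilon>0$, we have
$m_W(r_n<\varepsilon)\le C\varepsilon$. The points of $W$ whose components at times
$0,\ldots,n$ are all shorter than $\delta_0$ have total length at most $C\vartheta^n$.

\item On each unstable manifold, $r^s\ge c\inf_{n\ge0}\Lambda^nr_n$. Moreover,
$\mu(M_O\cap\{r^u<\varepsilon\})\le C\varepsilon$ for every scatterer $O$.

\item The holonomy along stable manifolds from an unstable curve $W$ to another one is
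absolutely continuous, and its Jacobian lies in $[c,C]$. On the points of its domain
which are mapped into a given component of $T^nW$, the logarithm of the Jacobian varies
by at most $C\vartheta^n$.
\end{enumerate}
\end{properties}

These are the hyperbolicity, distortion, growth and absolute continuity estimates
of~\cite[Chapters~4 and~5]{CM}. The second assertion of (III) is the iterated form of the
one-step expansion estimate. The proofs in~\cite{CM} are written for a compact table,
but they are local and only use the bounds on the curvature, on its derivative and on
the free flight. We refer to~\cite{Lenci03} for infinite tables and to~\cite{SYZ} for
uniformity over families of tables.

Set $\Gamma_\varepsilon:=\{x:\ r^u(T^nx)\ge\varepsilon\Lambda^{-n}\text{ for all }n\ge0\}$.
By (II), (III) and (IV), for every unstable manifold $W$,
\begin{equation}\label{eq:Gamma}
 m_W(W\setminus\Gamma_\varepsilon)\le C\varepsilon,\qquad\text{and}\qquad
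 r^s\ge c\,\varepsilon\ \text{ on }\Gamma_\varepsilon .
\end{equation}

We shall also need two geometric facts. Put
$\mu(O,O'):=\mu(M_O\cap T^{-1}M_{O'})$. By time reversal, $\mu(O,O')=\mu(O',O)$.

\begin{lemma}\label{lem:graph}
There exists $c_0>0$ such that, in every table:
\begin{enumerate}[(a)]
\item two scatterers at distance $d$ are joined by a chain $O_0,\ldots,O_m$ with
$m\le d^2/\tau_-^2$ and $\mu(O_i,O_{i+1})\ge c_0$ for all $i<m$;
\item the graph with edges $\{O,O'\}$ such that $\mu(O,O')>0$ contains a triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We follow the usual proof that the Gabriel graph is connected. Let $y\in O$ and
$y'\in O'$ realize the distance $d$, and consider the open disc with diameter $[y,y']$.
If another scatterer $O''$ meets this disc, then
$\dist(O,O'')^2+\dist(O'',O')^2\le d^2$. Both terms are at least $\tau_-^2$, so we
conclude by induction on $\lfloor d^2/\tau_-^2\rfloor$. Otherwise $d\le\tau_+$, and the
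other scatterers avoid this disc and the open discs of radius $\tau_-$ around $y$ and
$y'$. They are thus at distance at least $\tau_-/2$ from $[y,y']$. Since $O'$ contains
a disc of radius $1/\kappa_+$ tangent to it at $y'$, every trajectory leaving $O$ within
$c$ of $y$, with $|\varphi|\le c$, hits $O'$ next.

(b) Choose a line tangent to a scatterer $O'$ and to no other one. Starting from the
point of tangency, it first meets a scatterer $O$ in one direction and $O''$ in the
other one, both transversally. Nearby parallel lines which miss $O'$ show that
$\mu(O,O'')>0$. Those which meet $O'$ show that $\mu(O,O')>0$ and $\mu(O'',O')>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:gene}}\label{sec:gene}

The proof has two steps. The scenery seen during $n$ steps carries only $o(n)$ units of
entropy. In a Bernoulli system, an orbit can therefore be shadowed most of the time by a
second orbit which is independent of this scenery. We then show that such a shadowing
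forces too many coincidences between the two sceneries.

\subsection{Coupling in a Bernoulli system}

The next lemma is a form of extremality~\cite{Thouvenot,MS}. We write $H$ for the Shannon
entropy.

\begin{lemma}\label{lem:coupling}
Assume that $(X,\nu,S)$ is Bernoulli. Let $\Pcal$ be a measurable function on $X$ with
finitely many values, let $Q_n$ be measurable functions with countably many values such
that $H(Q_n)=o(n)$, and let $\varepsilon>0$. For all large $n$ there is a random pair
$(z,z')$ such that $z$ and $z'$ have law $\nu$, the point $z'$ is independent of
$Q_n(z)$, and
\begin{equation*}
 \Ebb\big[\#\{0\le k<n:\ \Pcal(S^kz)\ne\Pcal(S^kz')\}\big]\le\varepsilon n .
\end{equation*}
\end{lemma}

\begin{proof}
We use Marton's inequality~\cite{Marton}: if $\pi$ is a product probability on a product
of $N$ finite sets, and $\pi'$ has relative entropy $K$ with respect to $\pi$, then $\pi$
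and $\pi'$ admit a coupling for which the mean number of differing coordinates is at most
$\sqrt{NK/2}$.

Identify $S$ with a Bernoulli shift. There exist a finite partition of the alphabet, an
integer $m$, and a function $\Pcal'$ of the classes of the coordinates $-m,\ldots,m$,
such that $\nu(\Pcal\ne\Pcal')\le\varepsilon/3$. Let $w(z)$ be the word formed by the
classes of the coordinates $-m,\ldots,n+m-1$. Its law is a product measure. Its law
given $Q_n=\mathfrak q$ has relative entropy at most $-\ln\nu(Q_n=\mathfrak q)$ with
respect to this product.

Draw $\mathfrak q$ according to the law of $Q_n$. Draw two words $w,w'$ according to
Marton's coupling of the conditional and unconditional laws. Finally, draw $z$ from $\nu$
conditioned on $Q_n(z)=\mathfrak q$ and $w(z)=w$, and $z'$ from $\nu$ conditioned on
$w(z')=w'$. Then $z$ has law $\nu$, and so does $z'$ given $\mathfrak q$. By Jensen's
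inequality, the mean number of disagreements in the statement is at most
\begin{equation*}
 \frac{2\varepsilon n}{3}+(2m+1)\sqrt{(n+2m)H(Q_n)/2}=\frac{2\varepsilon n}{3}+o(n).\qedhere
\end{equation*}
\end{proof}

\subsection{Multiscale argument}

\begin{proof}[Proof of Theorem~\ref{thm:gene}]
Assume that the system is Bernoulli. Fix an integer $s\ge3/\beta$, and set $b:=2s$ and
$\theta:=\nu(B)/4$. Given an integer $n_0\ge8$, define $n_{j+1}:=n_j^s$. A
\emph{$j$-block} is an interval of integers $I=[in_j,(i+1)n_j)$. We say that $I$ is
\emph{good} for $z$ if
\begin{gather}
 \sum_{k\in I}|G(S^kz)|\le n_j^2,\label{eq:good1}\\
 \#\big\{(k,l)\in I^2:\ S^kz\in B,\ S^lz\in B,\ |G_k(z)-G_l(z)|\le n_j^\beta\big\}
 \le n_j^{2-\beta/2}.\label{eq:good2}
\end{gather}
By stationarity, (H3) and Markov's inequality, a given $j$-block fails to be good with
probability at most $C_*n_j^{-\beta/2}$, where $C_*$ does not depend on $j$ or $n_0$. We
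fix $n_0$ so large that
\begin{equation}\label{eq:n0}
 \sum_{j\ge0}C_*n_j^{-\beta/2}\le\frac\theta4,\qquad
 \Big(\frac{\theta^2}{2^jb}\Big)^2>n_j^{-\beta/2}\ \text{ for all }j\ge0,\qquad
 n_0^{24b}\,q^{n_0^2}\le\frac12 .
\end{equation}
Let $\square:=[-n_0,n_0]^2\cap\Z^2$, and let $\Pcal(z)$ be the restriction of $\zeta(z)$
to $\square$. Thus $\Pcal(S^kz)$ describes $\zeta(z)$ on $G_k(z)+\square$.

\medskip
\noindent\textbf{The explored scenery.}
Join $G_k$ to $G_{k+1}$ by a shortest lattice path, chosen by a fixed rule, and let
$\Acal_n$ be the union of these paths for $0\le k<n$. For every integer $K\ge1$,
\begin{equation*}
 \Ebb[\#\Acal_n]\le(2K+1)^2\,\Ebb[\#\{G_0,\ldots,G_{n-1}\}]+3n\,\Ebb\big[|G|\one_{\{|G|>K\}}\big].
\end{equation*}
Hence $\Ebb[\#\Acal_n]=o(n)$, by (H2) and dominated convergence. Let $Q_n$ be the pair
formed by $\Acal_n$ and the restriction of $\zeta$ to $\Acal_n+\square$. The set
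$\Acal_n$ is connected and contains $0$. So $Q_n$ takes at most $K_*^m$ values on
$\{\#\Acal_n=m\}$, for some $K_*$ depending only on $n_0$. Comparing the law of $Q_n$
with the weights $(2K_*)^{-m}$, whose sum is at most $1$, we get
\begin{equation*}
 H(Q_n)\le\ln(2K_*)\,\Ebb[\#\Acal_n]=o(n).
\end{equation*}

Take $n:=n_J$ with $J$ large, and let $(z,z')$ be given by Lemma~\ref{lem:coupling} with
$\varepsilon=\theta/2$. Write $G_k:=G_k(z)$ and $G'_k:=G_k(z')$. Let $E$ be the set of
times $0\le k<n$ such that:
\begin{itemize}
\item $S^kz'\in B$ and $\Pcal(S^kz)=\Pcal(S^kz')$;
\item for each $j\le J$, the $j$-block containing $k$ is good for both $z$ and $z'$.
\end{itemize}
By~\eqref{eq:n0}, $\Ebb[\#E]\ge3\theta n$. Therefore
\begin{equation}\label{eq:dense}
 \operatorname{Prob}(\#E\ge2\theta n)\ge\theta .
\end{equation}

\medskip
\noindent\textbf{Patterns.}
We define deterministic families $\Tcal_j$ of finite subsets of $\Z^2\times\Z^2$. The
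family $\Tcal_0$ consists of the singletons $\{u\}$ with $|u|\le n_0^2$. For $j\ge1$, the
family $\Tcal_j$ consists of the sets $\bigcup_{i=1}^b(u_i+P_i)$ with $|u_i|\le n_j^2$ and
$P_i\in\Tcal_{j-1}$. We have $\#\Tcal_0\le n_0^{12}$ and
$\#\Tcal_j\le(n_j^{12}\,\#\Tcal_{j-1})^b$. Since $\ln n_j=(b/2)^j\ln n_0$, this gives
\begin{equation}\label{eq:count}
 b^{-J}\ln\#\Tcal_J\le12\ln n_0+12b\ln n_0\sum_{j\ge1}2^{-j}\le24b\ln n_0 .
\end{equation}

Call a $j$-block $I$ \emph{rich} if $\#(E\cap I)\ge(2-2^{-j})\theta n_j$. A rich block
meets $E$, so it is good for $z$ and $z'$. We claim that each rich $j$-block
$I=[t,t+n_j)$ contains a set $E_I\subset E$ of $b^j$ times such that
\begin{equation}\label{eq:claim}
 \{(G_k-G_t,\,G'_k-G'_t):\ k\in E_I\}\in\Tcal_j,\qquad
 |G'_k-G'_l|>n_0^2\ \text{ for distinct }k,l\in E_I .
\end{equation}

For $j=0$, any single element of $E\cap I$ will do, by~\eqref{eq:good1}. Let $j\ge1$.
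Among the $(j-1)$-blocks contained in $I$, the rich ones have proportion at least
$2^{-j}\theta$. Choose a maximal family of them whose starting positions, for the walk
$G'$, are at mutual distances larger than $3n_{j-1}^2$.

Suppose that this family has fewer than $b$ members. By maximality, at least
$2^{-j}\theta n_j/(bn_{j-1})$ rich sub-blocks start within $3n_{j-1}^2$ of one point.
Together they contain at least $2^{-j}\theta^2n_j/b$ elements of $E$.
By~\eqref{eq:good1}, the positions of $G'$ at these times are at mutual distances at most
$8n_{j-1}^2\le n_j^\beta$. In view of~\eqref{eq:n0}, this contradicts~\eqref{eq:good2}
for $z'$.

We can thus pick $b$ members $I'$ of the family, and let $E_I$ be the union of the sets
$E_{I'}$. By~\eqref{eq:good1}, the first condition in~\eqref{eq:claim} holds, and
positions coming from different sub-blocks are at distance larger than
$n_{j-1}^2\ge n_0^2$. The claim is proved.

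\medskip
\noindent\textbf{Conclusion.}
Let $\mathfrak q=(\Acal,\eta)$ be a value of $Q_n$. Let $U(\mathfrak q)$ be the set of
$\eta'\in\{0,1\}^{\Z^2}$ for which there exists $P\in\Tcal_J$, with $b^J$ elements, such
that:
\begin{itemize}
\item the squares $a'+\square$, for $(a,a')\in P$, are pairwise disjoint;
\item for each $(a,a')\in P$, we have $a\in\Acal$ and $\eta'(a'+\cdot)=\eta(a+\cdot)$ on
$\square$.
\end{itemize}
A given $P$ prescribes $\eta'$ at no fewer than $n_0^2b^J$ sites. By~\eqref{eq:count}
and~\eqref{eq:n0},
\begin{equation*}
 \Qbb(U(\mathfrak q))\le\big(n_0^{24b}q^{n_0^2}\big)^{b^J}\le2^{-b^J}.
\end{equation*}
By (H1), $\nu(\zeta\in U(\mathfrak q))$ tends to $0$ as $J\to\infty$, uniformly in
$\mathfrak q$. Since $z'$ is independent of $Q_n(z)$, the probability that
$\zeta(z')\in U(Q_n(z))$ tends to $0$ as well. On the other hand, if $\#E\ge2\theta n$,
then $[0,n)$ is rich, and~\eqref{eq:claim} shows that $\zeta(z')\in U(Q_n(z))$. This
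contradicts~\eqref{eq:dense}.
\end{proof}

\section{Estimates in a fixed table}\label{sec:fixed}

No randomness is involved in this section. Its goal is Proposition~\ref{prop:walk}, which
will provide (H2) and (H3). Lemmas~\ref{lem:close} and~\ref{lem:BV} will also give the
$K$-property.

Let $\Ucal_0$ be the $\sigma$-algebra of the partition into unstable manifolds, and let
$\Ucal_k:=T^{-k}\Ucal_0$. By (II), these $\sigma$-algebras increase to the full
$\sigma$-algebra. Let $E_k$ be the conditional expectation given $\Ucal_k$. We call a
real Borel function $v$ \emph{admissible} if it is square integrable on each $M_O$ and
constant on each stable manifold. To such a function we associate
\begin{equation}\label{eq:defs}
 h:=E_0v,\qquad
 D:=\sum_{k\ge0}\frac{\big(E_0\big[|E_{k+1}v-E_kv|^2\big]\big)^{1/2}}{(k+1)^2},\qquad
 \Delta:=|h-h\circ T|+D .
\end{equation}
The functions $h$ and $D$ are constant on unstable manifolds, where we compute them with
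the measures $\mu_W$. We discard the null set formed by the manifolds $W$ for which
$v\notin L^2(\mu_W)$, together with its iterates.

\subsection{Nearby unstable manifolds}

The first lemma rests on the coupling of unstable curves along stable manifolds, as
in~\cite{CD} and~\cite[Chapter~7]{CM}. We need a single coupling step.

\begin{lemma}\label{lem:close}
There exist $\gamma,\delta_1>0$ such that the following holds for every admissible $v$
and every $\delta\in(0,\delta_1]$. If $r^u(x)\ge\delta$, $r^u(y)\ge\delta$ and
$d(x,y)\le\gamma\delta$, then
\begin{equation*}
 |h(x)-h(y)|\le C_\delta\,(D(x)+D(y)).
\end{equation*}
\end{lemma}

\begin{proof}
Let $W:=W(x)$ and $W':=W(y)$. We may assume that they are distinct, hence disjoint. Take
the origin of $r$ at $x$.

\medskip
\noindent\textbf{Coupled sets.}
If $\gamma$ is small, both curves contain graphs over $[-3c_1\delta,3c_1\delta]$, for a
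constant $c_1$. The difference $g$ of these graphs has constant sign and bounded second
derivative, and $|g(0)|\le C\gamma\delta$. Hence
\begin{equation*}
 |g(r)|\le|g(r)+g(-r)|\le C(\gamma+\delta)\delta .
\end{equation*}
Let $J\subset W$ and $J'\subset W'$ be the parts of the graphs above
$[-2c_1\delta,2c_1\delta]$. Set $\varepsilon:=C_1(\gamma+\delta)\delta$ and
$\Gamma:=\Gamma_\varepsilon$. We choose $C_1$ large, and then $\gamma$ and $\delta_1$
small. By~\eqref{eq:Gamma} and transversality, each point of $J\cap\Gamma$ is then joined
to $W'$ by a stable arc of length at most $\varepsilon$, and each point of $J'\cap\Gamma$
is joined to $W$ in the same way. Let $\Hcal$ be the holonomy from $W$ to $W'$ along
these arcs. It is monotone, because stable manifolds do not cross. Put
\begin{equation*}
 Z:=\{z\in J\cap\Gamma:\ \Hcal z\in J'\cap\Gamma\},\qquad Z':=\Hcal Z .
\end{equation*}
The points of $J\cap\Gamma$ above $[-c_1\delta,c_1\delta]$ are mapped into $J'$. So,
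by~\eqref{eq:Gamma} and (V),
\begin{equation}\label{eq:Z}
 m_W(Z)\ge2c_1\delta-C\varepsilon\ge c_1\delta .
\end{equation}

\medskip
\noindent\textbf{Regularity.}
Say that a function $f$ on $W$ is \emph{regular} if $|f|\le C_\delta$ and
$\|f-E_kf\|_{L^2(\mu_W)}\le C_\delta(k+1)^{-2}$ for all $k\ge0$, and similarly on $W'$. A
product of two regular functions is regular. Let us show that $\one_Z$ and $\one_{Z'}$
are regular.

Let $\Gamma^j\subset W$ be defined by the conditions $r_n\ge\varepsilon\Lambda^{-n}$ for
$n\le j$ only. By (III), $m_W(\Gamma^j\setminus\Gamma)\le C\Lambda^{-j}$. The image under
$T$ of an unstable curve consists of boundedly many increasing curves, so it has bounded
length. It thus contains at most $C\Lambda^n/\varepsilon$ components of length at least
$\varepsilon\Lambda^{-n}$. Moreover, $\Gamma^j$ meets each atom of $\Ucal_j$ in an
interval. It follows that $\Gamma^j$ is a union of at most $\exp(C_\delta(j+1)^2)$
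intervals.

Hence $J\cap\Gamma$ coincides, outside a set of length $C\Lambda^{-j}$, with a union of at
most $\exp(C_\delta(j+1)^2)$ intervals. The same holds for $J'\cap\Gamma$. It also holds
for $Z$ and $Z'$, since $\Hcal$ and $\Hcal^{-1}$ are monotone and have bounded Jacobians.
The atoms of $\Ucal_k$ have length at most $C\Lambda^{-k}$, so
\begin{equation*}
 \|\one_Z-E_k\one_Z\|_{L^2(\mu_W)}^2\le C_\delta\big(\Lambda^{-j}+\exp(C_\delta(j+1)^2)\,\Lambda^{-k}\big).
\end{equation*}
The choice $j=\lfloor k^{1/3}\rfloor$ shows that $\one_Z$ is regular, and the same applies
to $\one_{Z'}$.

\medskip
\noindent\textbf{Martingale expansion.}
Let $f$ be the density with respect to $\mu_W$ of the normalized length on $Z$, and let
$f'$ be the density with respect to $\mu_{W'}$ of its image under $\Hcal$:
\begin{equation*}
 f=\frac{\one_Z}{m_W(Z)\,\rho_W},\qquad
 f'=\frac{\one_{Z'}\operatorname{Jac}(\Hcal^{-1})}{m_W(Z)\,\rho_{W'}} .
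\end{equation*}
Both are regular, by the previous step, \eqref{eq:Z}, (II) and (V). Since $v$ is
admissible, $\int fv\dd\mu_W=\int f'v\dd\mu_{W'}$. By orthogonality of martingale
increments and the Cauchy--Schwarz inequality,
\begin{equation*}
 \Big|\int fv\dd\mu_W-h(x)\Big|
 =\Big|\sum_{k\ge0}\int(E_{k+1}f-E_kf)(E_{k+1}v-E_kv)\dd\mu_W\Big|\le C_\delta D(x).
\end{equation*}
The same bound holds on $W'$, and the lemma follows.
\end{proof}

For a bounded function $u$ on $M$ and $t\in\R^2$, define
\begin{equation*}
 V_O(u,t):=\int_{M_O\cap(M_O-t)}|u(x+t)-u(x)|\,\min\{\cos\varphi(x),\cos\varphi(x+t)\}\dd r\dd\varphi .
\end{equation*}
Let $\chi:\R\to[0,1]$ be Lipschitz. We apply (IV) to the points $x$ such that
$r^u(x)<\delta$ or $r^u(x+t)<\delta$, and Lemma~\ref{lem:close} to the other ones. This gives
\begin{equation}\label{eq:V}
 V_O(\chi\circ h,t)\le C\delta+C_\delta\Lip(\chi)\,\|D\|_{L^2(M_O)}
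 \qquad\text{for }\delta\le\delta_1,\ |t|\le\gamma\delta .
\end{equation}

\subsection{Functions of bounded variation}

The next lemma plays the role of a local ergodic theorem. Level curves are stretched
exponentially, whereas only polynomially many scatterers are within reach.

\begin{lemma}\label{lem:BV}
Let $u$ be a bounded measurable function on $M$. Assume that there exists $K$ such that
$V_O(u\circ T^n,t)\le K|t|$ for all $O$, all $n\in\Z$ and all $t\in\R^2$. Then $u$ is
almost everywhere constant.
\end{lemma}

\begin{proof}
Each function $u\circ T^n$ has locally bounded variation in the interior of $M$, and its
gradient satisfies $\int_{M_O}\cos\varphi\dd|\nabla(u\circ T^n)|\le CK$. Write the
vector-valued measure $(\partial_\varphi u,-\partial_ru)$ as $\xi\,|\nabla u|$, where
$\xi$ is a unit vector field. This measure integrates tangent vectors along the level
curves of $u$. On the open set where $T^n$ is a diffeomorphism, $T^n$ maps these level
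curves to those of $u\circ T^{-n}$. Since $T^nM_O$ meets at most $Cn^2$ cylinders, we obtain
\begin{equation*}
 \int_{M_O\setminus\Scal^+}|DT^n\xi|_p\dd|\nabla u|\le CKn^2\qquad\text{for all }n\ge1 .
\end{equation*}
By (I), this forces $\xi_r\xi_\varphi<0$ at $|\nabla u|$-almost every point outside
$\Scal^+$. On any $C^1$ curve, $\xi$ is $|\nabla u|$-almost everywhere tangent to the
curve~\cite[Theorem~3.77]{AFP}. So, by (I) again, $\xi_r\xi_\varphi<0$ almost everywhere
on $\Scal^+$ too. The time-reversed argument gives $\xi_r\xi_\varphi>0$ almost
everywhere. Hence $\nabla u=0$, and $u$ is constant on each $M_O$.

The same conclusion applies to $u\circ T$. Thus, for each $O$, the function $u$ takes
the same value on all the $M_{O'}$ with $\mu(O,O')>0$. By Lemma~\ref{lem:graph}, any two
scatterers are joined by a path of even length in the corresponding graph. So $u$ is
constant.
\end{proof}

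\subsection{A Poincar\'e inequality}

Write $O\sim O'$ if $\dist(O,O')\le\tau_+$. A function $\psi$ on the set of scatterers is
also viewed as a function on $M$, and we set
\begin{equation*}
 \Dcal(\psi):=\sum_{O\sim O'}|\psi(O)-\psi(O')|^2 .
\end{equation*}
We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the scalar product
of $L^2(M,\mu)$. We denote by $\|\cdot\|_{O,R}$ the $L^2$ norm on the union of the
cylinders $M_{O'}$ with $\dist(O,O')\le R$. Given an admissible function $v$, let
$\mathfrak m(O)$ be a median of $h$ on $M_O$.

\begin{proposition}\label{prop:poincare}
For every admissible $v\in L^2(M,\mu)$,
\begin{equation*}
 \sum_O\Big(\int_{M_O}|h-\mathfrak m(O)|\dd\mu\Big)^2+\Dcal(\mathfrak m)\le C\|\Delta\|^2 .
\end{equation*}
\end{proposition}

We control $h-\mathfrak m$ first outside a small set, then on all long unstable
manifolds, and finally everywhere. In the next two lemmas, $v$ is admissible and belongs
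to $L^2(M,\mu)$.

\begin{lemma}\label{lem:measure}
For every $\eta>0$ there exists $R$, independent of the table, of $v$ and of $O$, such that
\begin{equation*}
 \mu\big(M_O\cap\{|h-\mathfrak m(O)|>R\|\Delta\|_{O,R}\}\big)\le\eta .
\end{equation*}
\end{lemma}

\begin{proof}
Assume that the statement fails for each $R=n$, with data $\omega_n$, $O_n$, $v_n$. Up to
changing the sign of $v_n$, there exists $\ell_n>n\|\Delta_n\|_{O_n,n}$ such that the function
\begin{equation*}
 u_n:=\min\big\{1,\,(h_n-\mathfrak m_n(O_n))_+/\ell_n\big\}
\end{equation*}
equals $1$ on a subset of $M_{O_n}$ of measure at least $\eta/2$. It also vanishes on at
least half of $M_{O_n}$.

After translating and extracting a subsequence, $\omega_n$ converges to a table $\omega$
and $O_n$ to a scatterer $O$ of $\omega$. We identify the cylinders of $\omega_n$ with
those of $\omega$ by rescaling the arc length. Then the collision maps $T_n$ converge
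almost everywhere to $T$, and the densities of the invariant measures converge uniformly
on each cylinder. For each scatterer $O'$ of $\omega$ and all large $n$, the definition
of $\Delta_n$ and~\eqref{eq:V} give
\begin{equation*}
 \|u_n-u_n\circ T_n\|_{L^2(M_{O'})}\le\frac Cn,\qquad
 \sup_{|t|\le\gamma\delta/2}V_{O'}(u_n,t)\le C\delta+\frac{C_\delta}n\quad(\delta\le\delta_1).
\end{equation*}
By the Kolmogorov--Riesz theorem, a subsequence of $(u_n)$ converges in $L^1(M_{O'})$ for
every $O'$. Its limit $u$ satisfies $V_{O'}(u,t)\le C|t|$. Approximating $u$ in $L^1$ by
continuous functions, and using the invariance of the measures, we see that
$u_n\circ T_n\to u\circ T$ in $L^1(M_{O'})$. Hence $u\circ T=u$, and $u$ is constant by
Lemma~\ref{lem:BV}. But $u$ takes each of the values $0$ and $1$ on a subset of $M_O$ of
positive measure, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:long}
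There exist constants $N$ and $R$ such that, for almost every unstable manifold
$W\subset M_O$ with $|W|\ge\delta_0$,
\begin{equation*}
 |h(W)-\mathfrak m(O)|\le C\|\Delta\|_{O,R}+C\int\Delta^*\dd\mu_W,\qquad\text{where }\
 \Delta^*:=\sum_{j=0}^N\Delta\circ T^j .
\end{equation*}
\end{lemma}

\begin{proof}
The image under $T^N$ of a stable manifold has length at most $C_2\Lambda^{-N}$. Set
$\delta:=C_2\Lambda^{-N}/\gamma$, where $N$ will be chosen below. Let $Z$ be the set of
points $x$ in the middle third of $W$ such that
\begin{equation*}
 x\in\Gamma_{\varepsilon_0},\qquad r^u(T^Nx)\ge\delta,\qquad
 \Delta^*(x)\le\varepsilon_0^{-1}\int\Delta^*\dd\mu_W .
\end{equation*}
By~\eqref{eq:Gamma}, (III) and Markov's inequality, we can fix a constant
$\varepsilon_0>0$ such that $m_W(Z)\ge\delta_0/6$ whenever $\delta\le\varepsilon_0$.

Let $Y$ be the union of the stable manifolds of the points of $Z$. For $|t|\le c$, each
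of them meets the unstable curve $W+(t,0)$. By (V), $Y$ intersects this curve in a set of
length at least $c$. Moreover $\cos\varphi\ge c$ near the middle third of $W$, because
$|W|\ge\delta_0$. By Fubini's theorem, $\mu(Y)\ge4\eta$ for a constant $\eta>0$ which
does not depend on $N$.

By (IV), $\mu(M_O\cap\{r^u\circ T^N<\delta\})\le CN^2\delta$. We fix $N$ such that this
is at most $\eta$ and $\delta\le\min\{\varepsilon_0,\delta_1\}$. We then take $R$ from
Lemma~\ref{lem:measure}, and enlarge it so that
$\|\Delta^*\|_{L^2(M_O)}\le(N+1)\|\Delta\|_{O,R}$. There exists $y\in Y$ such that
\begin{equation*}
 r^u(T^Ny)\ge\delta,\qquad|h(y)-\mathfrak m(O)|\le R\|\Delta\|_{O,R},\qquad
 \Delta^*(y)\le C\|\Delta\|_{O,R},
\end{equation*}
since each condition fails on a subset of $M_O$ of measure at most $\eta$. Let $x\in Z$
lie on the stable manifold of $y$. Lemma~\ref{lem:close} applies to $T^Nx$ and $T^Ny$.
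Telescoping along the two orbits, we get $|h(x)-h(y)|\le C(\Delta^*(x)+\Delta^*(y))$,
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
Assume first that $\mu(O,O')\ge c_0$, and apply Lemma~\ref{lem:measure} with
$\eta=c_0/4$. We find a point $x\in M_O\cap T^{-1}M_{O'}$ at which
$|h(x)-\mathfrak m(O)|$, $|h(Tx)-\mathfrak m(O')|$ and $\Delta(x)$ are all bounded by
$C(\|\Delta\|_{O,R}+\|\Delta\|_{O',R})$. The same bound then holds for
$|\mathfrak m(O)-\mathfrak m(O')|$. By Lemma~\ref{lem:graph}(a), after enlarging $R$, we
have $|\mathfrak m(O)-\mathfrak m(O')|\le C\|\Delta\|_{O,R}$ whenever $O\sim O'$. There
are boundedly many scatterers within distance $R$ of a given one, so
$\Dcal(\mathfrak m)\le C\|\Delta\|^2$.

Let $w:=h-\mathfrak m$, let $L$ be the union of the unstable manifolds of length at least
$\delta_0$, and put
\begin{equation*}
 g:=|w-w\circ T|+|w|\one_L .
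\end{equation*}
The bound on $\Dcal(\mathfrak m)$, Lemma~\ref{lem:long} and Jensen's inequality give
$\|g\|\le C\|\Delta\|$. Let $\sigma\ge0$ be the first entrance time into $L$. By (III),
$\mu_W(\sigma\ge n)\le C\vartheta^n/|W|$. Treating the manifolds shorter than
$\vartheta^{n/2}$ with (IV), we get $\mu(M_O\cap\{\sigma\ge n\})\le C\vartheta^{n/2}$.
Since $|w|\le\sum_{n\ge0}\one_{\{\sigma\ge n\}}\,g\circ T^n$, the Cauchy--Schwarz
inequality yields
\begin{equation*}
 \int_{M_O}|w|\dd\mu\le C\sum_{n\ge0}\vartheta^{n/4}\|g\circ T^n\|_{L^2(M_O)} .
\end{equation*}
We take the $\ell^2$ norm with respect to $O$ and use $\|g\circ T^n\|=\|g\|$.
\end{proof}

\subsection{Recurrence and spreading}

\begin{proposition}\label{prop:walk}
The following statements hold in every table.
\begin{enumerate}[(a)]
\item For each scatterer $O$, almost every point of $M_O$ returns to $M_O$.
\item Let $M(R)$ be the set of points whose cell has norm at most $R$. For all $R,n\ge1$,
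\begin{equation*}
 \sum_{k=0}^{n-1}\mu\big(M(R)\cap T^{-k}M(R)\big)\le CR^4\sqrt n .
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda\in[1/2,1)$. We shall use the functions
\begin{equation*}
 v:=\lambda^{\sigma_O}\ \text{ for (a)},\qquad
 v:=\sum_{k\ge0}\lambda^k\one_{M(R)}\circ T^k\ \text{ for (b)},
\end{equation*}
where $\sigma_O\in[0,\infty]$ is the first entrance time into $M_O$. They belong to
$L^2(M,\mu)$. They depend only on the sequence of present and future scatterers, so they
are admissible.

In both cases, for each $k\ge0$, we can write $v=f_k+g_k\cdot v\circ T^{k+1}$, where $f_k$
and $g_k$ are $\Ucal_k$-measurable and $|g_k|\le1$. As $E_1(v\circ T)=h\circ T$, we get
\begin{equation*}
 E_{k+1}v-E_kv=g_k\cdot\big(h\circ T-E_0(h\circ T)\big)\circ T^k .
\end{equation*}
Its norm is at most $\|h\circ T-h\|$, because $h$ is $\Ucal_0$-measurable. Hence
$\|\Delta\|\le3\|h-h\circ T\|$. Furthermore,
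\begin{equation}\label{eq:test}
 \langle\psi,v-\lambda v\circ T\rangle=\langle\psi,h-\lambda h\circ T\rangle
\end{equation}
for every $\Ucal_0$-measurable $\psi\in L^2(M,\mu)$. With $\psi=h$, this gives
\begin{equation}\label{eq:energy}
 \Ecal:=\langle h,v-\lambda v\circ T\rangle
 =(1-\lambda)\|h\|^2+\frac\lambda2\|h-h\circ T\|^2
 \ge(1-\lambda)\|h\|^2+\frac{\|\Delta\|^2}{36}.
\end{equation}

\medskip
\noindent\textbf{Proof of (a).}
Here $0\le h\le1$ and $v-\lambda v\circ T=\one_{M_O}(1-\lambda v\circ T)$. So
$\Ecal\le\mu(M_O)$, and $\|\Delta\|\le C$ uniformly in $\lambda$. Let $Y$ be the set of
points of $M_O$ which never return; on $Y$ we have $v\circ T=0$. Let $\psi$ be a finitely
supported function on the scatterers with $\psi(O)=1$. By~\eqref{eq:test},
\begin{equation*}
 \mu(Y)\le\langle\psi,h-\lambda h\circ T\rangle
 \le\langle\psi-\psi\circ T^{-1},h\rangle+(1-\lambda)\|\psi\|_{L^1(\mu)} .
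\end{equation*}
We split $h$ as $(h-\mathfrak m)+\mathfrak m$. First,
\begin{equation*}
 |\langle\psi-\psi\circ T^{-1},h-\mathfrak m\rangle|
 \le\sum_{O'}\max_{O''\sim O'}|\psi(O')-\psi(O'')|\int_{M_{O'}}|h-\mathfrak m|\dd\mu .
\end{equation*}
Second, by the symmetry of $\mu(\cdot,\cdot)$,
\begin{equation*}
 \langle\psi-\psi\circ T^{-1},\mathfrak m\rangle
 =\frac12\sum_{O',O''}\mu(O',O'')\,(\psi(O')-\psi(O''))\,(\mathfrak m(O')-\mathfrak m(O'')).
\end{equation*}
By Proposition~\ref{prop:poincare}, both terms are at most $C\Dcal(\psi)^{1/2}$. Letting
$\lambda\to1$, we obtain $\mu(Y)\le C\Dcal(\psi)^{1/2}$. Now take
\begin{equation*}
 \psi(O'):=\Big(1-\frac{\ln(1+\dist(O,O'))}{\ln K}\Big)_+ .
\end{equation*}
There are at most $C(j+1)$ scatterers whose distance to $O$ lies in $[j,j+1]$, so
$\Dcal(\psi)\le C/\ln K$. Letting $K\to\infty$ gives $\mu(Y)=0$.

\medskip
\noindent\textbf{Proof of (b).}
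Here $v-\lambda v\circ T=\one_{M(R)}$, so
$\Ecal=\langle h,\one_{M(R)}\rangle=\langle v,\one_{M(R)}\rangle$. Let $\bar h(O)$ be the
mean of $h$ on $M_O$. Then $\Ecal\le CR^2\sup\bar h$. By
Proposition~\ref{prop:poincare} and~\eqref{eq:energy},
\begin{equation*}
 \Dcal(\bar h)\le C\Ecal,\qquad\sum_O\bar h(O)^2\le\frac{C\Ecal}{1-\lambda}.
\end{equation*}
The graph defined by $\sim$ is infinite, connected and locally finite. So each scatterer
$O_0$ is the origin of an infinite simple path $(O_i)_{i\ge0}$, along which $\bar h$ tends
to $0$. As in the one-dimensional Nash inequality,
\begin{equation*}
 \bar h(O_0)^2\le\sum_{i\ge0}|\bar h(O_i)^2-\bar h(O_{i+1})^2|
 \le2\Big(\sum_O\bar h(O)^2\Big)^{1/2}\Dcal(\bar h)^{1/2}\le\frac{C\Ecal}{\sqrt{1-\lambda}} .
\end{equation*}
Therefore $\Ecal\le CR^4(1-\lambda)^{-1/2}$. We conclude by taking $\lambda=1-1/(2n)$,
for which $\lambda^k\ge1/2$ when $k<n$.
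\end{proof}

\section{Proofs for the random Lorentz gas}\label{sec:random}

We use three classical results.
\begin{itemize}
\item \emph{The Rokhlin--Sinai theorem}~\cite{Rokhlin}. Let $S$ be an invertible
probability preserving map, and let $\mathcal F\subset S^{-1}\mathcal F$ be a
$\sigma$-algebra whose iterates generate the full $\sigma$-algebra. Then $\mathcal F$
contains the Pinsker $\sigma$-algebra of $S$. The map $S$ is $K$ exactly when the latter
is trivial.
\item \emph{Sinai's factor theorem for $\Z^2$}~\cite{OW87}. An ergodic action with
positive entropy has every Bernoulli action of smaller entropy as a factor.
\item \emph{The Kesten--Spitzer--Whitman theorem}~\cite[Section~6.3]{Durrett}. For a
lattice walk with stationary ergodic steps, the number of sites visited up to time $n$,
divided by $n$, converges almost surely to the probability of never returning to the
origin.
\end{itemize}

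\subsection{The collision map}

\begin{proof}[Proof of Theorem~\ref{thm:map}]\

\smallskip
\noindent\textbf{The Kolmogorov property.}
For $\bar x=(\omega,x)\in\bM$, set $\overline W(\bar x):=(\omega,W(x))$. The preimage
under $T$ of an unstable manifold lies in a single unstable manifold, so
$\overline W(\bT\bar x)$ determines $\overline W(\bar x)$. By (II), the sequence
$(\overline W(\bT^n\bar x))_{n\ge0}$ determines $\bar x$. Hence the Pinsker
$\sigma$-algebra is contained in $\sigma(\overline W)$. Applying this to $\bT^{-1}$, we
get the same inclusion for stable manifolds.

Let $A$ be a set in the Pinsker $\sigma$-algebra. In a table $\omega$, define
$u_\omega(x):=\one_A(\omega-a,x-a)$, where $a$ is the cell of $x$. All the sets $\bT^{-n}A$
belong to the Pinsker $\sigma$-algebra. By stationarity, for almost every $\omega$ and all
$n\in\Z$, the function $u_\omega\circ T^n$ is therefore $\Ucal_0$-measurable and coincides
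almost everywhere with an admissible function $v$. For this function, $h=v$ and $D=0$
almost everywhere. By~\eqref{eq:V}, $V_O(u_\omega\circ T^n,t)\le C|t|$. By
Lemma~\ref{lem:BV}, $u_\omega$ is almost everywhere equal to a constant. This constant is
a translation invariant function of $\omega$. Since $\Pbb$ is ergodic, $A$ is trivial.
This proves (i).

\medskip
\noindent\textbf{The walk and the scenery.}
Assume now that $\Pbb$ has positive entropy. By Sinai's factor theorem, there is a
measurable map $\zeta_0:\Omega\to\{0,1\}^{\Z^2}$, whose law is a measure $\Qbb$ as in (H1),
such that $\zeta_0(\omega-a)=\zeta_0(\omega)(a+\cdot)$. We view $\zeta_0$ as a function on
$\bM$. The projection of $\bmu$ on $\Omega$ is absolutely continuous with respect to $\Pbb$.

By Proposition~\ref{prop:walk}(a) and the Kesten--Spitzer--Whitman theorem,
\begin{equation}\label{eq:range}
 \#\{F_0,\ldots,F_{n-1}\}=o(n)\qquad\bmu\text{-almost surely}.
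\end{equation}
Integrating Proposition~\ref{prop:walk}(b) with respect to $\Pbb$, we get
\begin{equation}\label{eq:spread}
 \sum_{k=0}^{n-1}\bmu(|F_k|\le R)\le CR^4\sqrt n\qquad\text{for all }R,n\ge1 .
\end{equation}

\medskip
\noindent\textbf{Kakutani equivalent systems.}
Let $(X,\nu,S)$ be an ergodic system whose induced map on a set $B$ is isomorphic to the
induced map of $\bT$ on a set $A$. We identify $B$ with $A$. Let $\ell_i$ be the time of
the $i$-th return to $A$ under $\bT$. For $z\in X$, let $\pi(z)\in A$ be the last point
of $B$ in the sequence $\ldots,S^{-1}z,z$. Define
\begin{equation*}
 \zeta(z):=\zeta_0(\pi(z)),\qquad G(z):=\one_B(Sz)\,F_{\ell_1}(\pi(z)).
\end{equation*}
By Kac's formula, $G$ is integrable, and $(G,\zeta)$ is a walk in a scenery. The measure
$\pi_*\nu$ is absolutely continuous with respect to $\bmu$, which gives (H1). The points
$G_0(z),\ldots,G_{n-1}(z)$ are among the $F_k(\pi(z))$ with $k\le\ell_n(\pi(z))$, and
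$\ell_n=O(n)$ almost surely. So (H2) follows from~\eqref{eq:range}.

Let $\beta:=1/16$. For $z\in B$, the times $k<n$ such that $S^kz\in B$ correspond to
distinct indices $i<n$, with $G_k=F_{\ell_i}$. Hence the sum in (H3) is at most a constant
times
\begin{equation*}
 n\,\bmu\big(A\cap\{\ell_n>n^{5/4}\}\big)+\sum_{0\le k\le n^{5/4}}\bmu(|F_k|\le n^{1/16}).
\end{equation*}
The first term is $O(n^{3/4})$ by Kac's formula and Markov's inequality. The second one is
$O(n^{7/8})$ by~\eqref{eq:spread}. Thus (H3) holds, and $S$ is not Bernoulli by
Theorem~\ref{thm:gene}. This proves (ii).
\end{proof}

\subsection{The flow}

For the $K$-property we use the classical relation between the time shift around a
stable--unstable quadrilateral and its area (see~\cite{Sinai} and~\cite[Chapter~6]{CM}).

\begin{proof}[Proof of Theorem~\ref{thm:flow}]\

\smallskip
\noindent\textbf{The Kolmogorov property.}
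Wherever $T$ is smooth, the first variation formula for the length reads
\begin{equation}\label{eq:action}
 {\rm d}\tau=T^*(\sin\varphi\dd r)-\sin\varphi\dd r .
\end{equation}
For $\bar x=(\omega,x)$, let $\alpha(\bar x)$ be the integral of $\sin\varphi\dd r$ along
$W(x)$, from its midpoint to $x$. This function is bounded. By~\eqref{eq:action},
$\tau+\alpha-\alpha\circ\bT$ is a function of $\overline W\circ\bT$. To a point
$z=\Phi_t\bar x$, with $\bar x\in\bM$ and $t\in\R$, we attach the sequence
\begin{equation*}
 \big(\overline W(\bT^n\bar x),\,t_n\big)_{n\in\Z},\qquad
 t_n:=\tau_n(\bar x)-t-\alpha(\bT^n\bar x),
\end{equation*}
where $\tau_n(\bar x)$ is the time of the $n$-th collision. Up to a shift of the index,
this sequence depends only on $z$. Each term determines all the preceding ones, and
$t_n\to\pm\infty$ as $n\to\pm\infty$. Replacing $z$ by $\Phi_sz$ subtracts $s$ from each $t_n$.

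Let $\Theta(z)$ be the first term with $t_n>0$. Then $\Theta(\Phi_sz)$ determines
$\Theta(z)$, and $(\Theta(\Phi_{ks}z))_{k\ge0}$ determines $z$. So $\sigma(\Theta)$
contains the Pinsker $\sigma$-algebra of $\Phi_s$. Let $A$ belong to the latter. For every
$k\ge0$, $\one_A(z)$ is a function of $\Theta(\Phi_{-ks}z)$. As soon as $t_0>-ks$, this
quantity is determined by the term of index $0$. Hence $\one_A(\Phi_t\bar x)$ is almost
everywhere a function of $\overline W(\bar x)$ and $t+\alpha(\bar x)$. The same argument
applies to stable manifolds, for which each term determines the following ones.

Let $f_{\bar x}\in L^\infty(\R)$ be the class of $t\mapsto\one_A(\Phi_t\bar x)$. We have
shown that there is a subset of $\bM$ of full measure on which the following holds. If
$x$ and $y$ lie on one stable or unstable manifold of a table $\omega$, then
\begin{equation}\label{eq:shift}
 f_{(\omega,y)}=f_{(\omega,x)}\Big(\cdot+\int_x^y\sin\varphi\dd r\Big),
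\end{equation}
the integral being taken along this manifold. The function $f_{\bT\bar x}$ is a translate
of $f_{\bar x}$, and $\bT$ is ergodic. So we may also assume that the infimum of the
positive periods of $f_{\bar x}$ takes the same value in $[0,\infty]$ throughout this set.

Let $\delta>0$ be small. In a typical table, the set $\{r^u\ge\delta\}$ has positive
measure. It thus contains two points at distance at most $\gamma\delta$ which lie on
distinct typical unstable manifolds. By~\eqref{eq:Z} and (V), these manifolds are joined
by two stable arcs whose four endpoints belong to our set of full measure. We obtain a
quadrilateral whose $\mu$-measure is positive and at most $C\delta^2$.
By~\eqref{eq:shift} and Stokes' formula, this measure is a period of $f_{\bar x}$ at each
vertex. Since $\delta$ is arbitrary, almost every $f_{\bar x}$ has arbitrarily small
periods, and is therefore constant. So $A$ is invariant under the flow, which is ergodic.
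Hence $A$ is trivial and $\Phi_s$ is $K$.

\medskip
\noindent\textbf{Failure of the Bernoulli property.}
Assume that $\Pbb$ has positive entropy. Powers of a Bernoulli system are Bernoulli, so we
may suppose that $s\ge\tau_+$. For a point $z$ of the suspension, let $\pi(z)\in\bM$ be
its last collision, and let $j_k(z)$ be the number of collisions in the time interval
$(0,ks]$. Set $\zeta:=\zeta_0\circ\pi$ and $G(z):=F_{j_1(z)}(\pi(z))$. This is a walk in a
scenery over $\Phi_s$, and $G_k(z)=F_{j_k(z)}(\pi(z))$. The sequence $(j_k)$ is strictly
increasing, with $j_k\le k(1+s/\tau_-)$. The law of $\pi$ has a bounded density with
respect to $\bmu$. Hence (H1) holds, (H2) follows from~\eqref{eq:range}, and (H3) follows
from~\eqref{eq:spread}, with $\beta=1/16$ and $B$ equal to the whole space.
Theorem~\ref{thm:gene} shows that $\Phi_s$ is not Bernoulli.
\end{proof}

\begin{remark}[Other random media]
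Theorem~\ref{thm:gene} allows unbounded steps. However, Section~\ref{sec:fixed} uses the
uniform bounds on the geometry, both in Properties~\ref{prop:std} and in the compactness
argument of Lemma~\ref{lem:measure}. Our proof therefore does not cover tables with
infinite horizon or Poisson distributed scatterers. It also leaves undecided the Bernoulli
property for aperiodic laws with zero entropy.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation
and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{CL} G.~Canestrari and M.~Lenci, K-mixing for aperiodic Lorentz gases, preprint,
arXiv:2607.24498 (2026).

\bibitem{CD} N.~Chernov and D.~Dolgopyat, Brownian Brownian motion~I, \emph{Mem. Amer.
Math. Soc.} \textbf{198} (2009), no.~927.

\bibitem{CH} N.~Chernov and C.~Haskell, Nonuniformly hyperbolic K-systems are Bernoulli,
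\emph{Ergodic Theory Dynam. Systems} \textbf{16} (1996), 19--44.

\bibitem{CM} N.~Chernov and R.~Markarian, \emph{Chaotic billiards}, Mathematical Surveys
and Monographs 127, Amer. Math. Soc., 2006.

\bibitem{CLS} G.~Cristadoro, M.~Lenci and M.~Seri, Recurrence for quenched random Lorentz
tubes, \emph{Chaos} \textbf{20} (2010), 023115.

\bibitem{DDKN} D.~Dolgopyat, C.~Dong, A.~Kanigowski and P.~N\'andori, Flexibility of
statistical properties for smooth systems satisfying the central limit theorem,
\emph{Invent. Math.} \textbf{230} (2022), 31--120.

\bibitem{Durrett} R.~Durrett, \emph{Probability: theory and examples}, fifth edition,
Cambridge University Press, 2019.

\bibitem{Feldman} J.~Feldman, New $K$-automorphisms and a problem of Kakutani,
\emph{Israel J. Math.} \textbf{24} (1976), 16--38.

\bibitem{GO} G.~Gallavotti and D.~Ornstein, Billiards and Bernoulli schemes, \emph{Comm.
Math. Phys.} \textbf{38} (1974), 83--101.

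\bibitem{dHS} F.~den Hollander and J.~Steif, Mixing properties of the generalized
$T,T^{-1}$-process, \emph{J. Anal. Math.} \textbf{72} (1997), 165--202.

\bibitem{Kalikow} S.~Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli,
\emph{Ann. of Math.} \textbf{115} (1982), 393--409.

\bibitem{KRV} A.~Kanigowski, F.~Rodriguez Hertz and K.~Vinhage, On the non-equivalence of
the Bernoulli and $K$ properties in dimension four, \emph{J. Mod. Dyn.} \textbf{13}
(2018), 221--250.

\bibitem{Katok} A.~Katok, Smooth non-Bernoulli $K$-automorphisms, \emph{Invent. Math.}
\textbf{61} (1980), 291--299.

\bibitem{Lenci03} M.~Lenci, Aperiodic Lorentz gas: recurrence and ergodicity,
\emph{Ergodic Theory Dynam. Systems} \textbf{23} (2003), 869--883.

\bibitem{Lenci06} M.~Lenci, Typicality of recurrence for Lorentz gases, \emph{Ergodic
Theory Dynam. Systems} \textbf{26} (2006), 799--820.

\bibitem{Marton} K.~Marton, Bounding $\bar d$-distance by informational divergence: a
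method to prove measure concentration, \emph{Ann. Probab.} \textbf{24} (1996), 857--866.

\bibitem{MS} K.~Marton and P.~Shields, The positive-divergence and blowing-up properties,
\emph{Israel J. Math.} \textbf{86} (1994), 331--348.

\bibitem{Mathieu} P.~Mathieu, Carne--Varopoulos bounds for centered random walks,
\emph{Ann. Probab.} \textbf{34} (2006), 987--1011.

\bibitem{Ornstein} D.~Ornstein, An example of a Kolmogorov automorphism that is not a
Bernoulli shift, \emph{Adv. Math.} \textbf{10} (1973), 49--62.

\bibitem{ORW} D.~Ornstein, D.~Rudolph and B.~Weiss, Equivalence of measure preserving
transformations, \emph{Mem. Amer. Math. Soc.} \textbf{37} (1982), no.~262.

\bibitem{OW87} D.~Ornstein and B.~Weiss, Entropy and isomorphism theorems for actions of
amenable groups, \emph{J. Anal. Math.} \textbf{48} (1987), 1--141.

\bibitem{OW91} D.~Ornstein and B.~Weiss, Statistical properties of chaotic systems,
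\emph{Bull. Amer. Math. Soc.} \textbf{24} (1991), 11--116.

\bibitem{Rokhlin} V.~Rokhlin, Lectures on the entropy theory of measure-preserving
transformations, \emph{Russian Math. Surveys} \textbf{22} (1967), no.~5, 1--52.

\bibitem{Rudolph} D.~Rudolph, Asymptotically Brownian skew products give non-loosely
Bernoulli $K$-automorphisms, \emph{Invent. Math.} \textbf{91} (1988), 105--128.

\bibitem{Sinai} Ya.~Sinai, Dynamical systems with elastic reflections, \emph{Russian Math.
Surveys} \textbf{25} (1970), no.~2, 137--189.

\bibitem{SYZ} M.~Stenlund, L.-S.~Young and H.-K.~Zhang, Dispersing billiards with moving
scatterers, \emph{Comm. Math. Phys.} \textbf{322} (2013), 909--955.

\bibitem{Thouvenot} J.-P.~Thouvenot, Entropy, isomorphism and equivalence in ergodic
theory, in \emph{Handbook of dynamical systems}, Vol.~1A, North-Holland, 2002, 205--238.

\end{thebibliography}

\end{document}
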